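\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\quot}{\mathbf{X}}
\newcommand{\height}{\mathrm{ht}}
\newcommand{\im}{\mathrm{Im}}
\newcommand{\Hk}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}
\title[Sparse equidistribution under dilation]{Equidistribution of arbitrary sparse sets
under dilation, and prime points on horocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
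We study sparse equidistribution on $\SL_2(\Z)\backslash \SL_2(\R)$ by sieving on the
projective line. Any separated set of polynomial size, however sparse, is shown to
equidistribute (up to escape of mass) under logarithmically almost all of a short range of
dilations $z\mapsto rz$. For an arbitrary set of $T^{1/2+\delta}$ separated times on the
closed horocycle of length $T$ we obtain a power saving, from a sharp bound for all even
moments of sums of dilates. As an application, the prime points $(p+i)/N$, $p\le N$, of
Sarnak and Ubis equidistribute as $N\to\infty$ outside a set with $Y^{o(1)}$ elements up to
$Y$. With no exceptions, their limit measures have density between $0.705$ and $1.576$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction.}

\subsection{General introduction.}
Let $G=\SL_2(\R)$, let $\Gamma\subset G$ be a lattice, and let $n(t)$ be the horocycle flow
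on $\Gamma\backslash G$. Conjectures of Margulis and Shah \cite{Shah} predict that a
non-periodic orbit remains equidistributed when it is sampled at the times $j^c$, at
polynomial times, or at the primes. Venkatesh \cite[Thm.~3.1]{V} proved this for cocompact
$\Gamma$ and the times $j^c$ with $c$ close to $1$. He placed it among a wider class of
problems, in which a thin subset of an equidistributed set is to be shown equidistributed.

His argument, and those that have followed it, ask two things of the subset. It must be
fairly dense, and it must be nearly invariant under some translations. The squares, for
instance, satisfy neither requirement. In this paper we take $\Gamma=\SL_2(\Z)$ and show that
both requirements can be dropped, at the cost of an average over a short family of
dilations $z\mapsto rz$. For primes on closed horocycles this average comes for free, from
the bilinear sums of the sieve. The results are as follows; all are unconditional.

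\begin{enumerate}
\item Sec.~\ref{sec:any} deals with sets of any polynomial sparsity. Take $T^{\delta}$
elements of $G$ of norm at most $T$, separated modulo the stabilizer of the cusp.
Thm.~\ref{thm:any} says that their $r$th dilates equidistribute, up to escape of mass, for
logarithmically almost all $r\le T^{\kappa}$. Here $0<\kappa<\delta$ are arbitrary. This
applies to \emph{every} non-periodic horocycle orbit, sampled along \emph{any} separated
sequence of polynomial growth (Cor.~\ref{cor:shah}).

\item Sec.~\ref{sec:power} deals with the closed horocycle of length $T$, on which we
multiply time by a prime $p\asymp K$. Thm.~\ref{thm:moment} says that the resulting
functions obey the $2k$th moment bound of independent random variables as long as
$K^{2k-1}\le T$. We deduce in Thm.~\ref{thm:half} a power-saving equidistribution theorem
for an arbitrary set of $T^{1/2+\delta}$ separated times and almost all $p\asymp T^{\kappa}$.
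The direct use of the Lindel\"of hypothesis would need $T^{1-\kappa}$ times.

\item Sec.~\ref{sec:primes} deals with the prime Hecke orbits $\{(p+i)/N:p\le N\}$. Sarnak
and Ubis \cite{SU} showed, assuming the Ramanujan and Selberg conjectures, that their limit
measures have density between $1/5$ and $9/5$. The expected density is $1$.
Thm.~\ref{thm:primes} proves the expected statement outside a set of $N$ with counting
function $Y^{o(1)}$, and gives the bounds $0.705$ and $1.576$ for all $N$.
\end{enumerate}

We do not prove the conjectures of Margulis and Shah. Cor.~\ref{cor:shah} concerns most
dilates of a given initial point, and gives no information on that point itself. Nor can we
show that the exceptional set in Thm.~\ref{thm:primes} is empty.

\subsection{Discussion of method: dilation and the projective line.}
Let $f$ be a function on $\Gamma\backslash G$, and let $a(p)\in G$ act as $z\mapsto pz$.
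Write $g=\gamma u$ with $\gamma\in\Gamma$ and $u$ in a fundamental domain. Then
$\Gamma a(p)g$ is one of the $p+1$ Hecke neighbours of $\Gamma u$. Which one it is depends
only on the bottom row $(c:d)$ of $\gamma$, reduced modulo $p$.

Thus all the values $f(a(p)g)$ are governed by the reductions of a \emph{single} rational
point $(c:d)\in\PP^1(\Q)$, whose height is polynomial in $\|g\|$. The full set of Hecke
neighbours is equidistributed. So a set of $g$ that is badly distributed after many dilations
produces a set of rational numbers that is badly distributed modulo many primes, and sieve
inequalities force such a set to be small.

We use two such inequalities. Gallagher's larger sieve applies to sets of any polynomial size
but yields only a bounded density; an amplifier made of small primes converts this to
equidistribution. Young's large sieve for rational numbers needs more points, and yields a
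power saving.

\subsection{Connection to existing methods.}
The range of $c$ in \cite{V} was made independent of $\Gamma$ by Tanis and Vishe \cite{TV},
and enlarged by Flaminio, Forni and Tanis \cite{FFT}. Kanigowski and Radziwi{\l}{\l}
\cite{KR} obtain density results at times $j^{2-\delta}$, and Forni, Kanigowski and
Radziwi{\l}{\l} \cite{FKR} treat products of two primes. For polynomial times, Katz
\cite{Katz} bounds the dimension of the set of bad initial points. Sparse subsets of closed
horocycles with arithmetic structure are studied in \cite{MS} and \cite{ELS}; the latter
paper also exploits multiplication by primes.

Several of our steps are borrowed. The larger sieve is from \cite{Gal}, and was used for
rational points in \cite{EEHK}. Extracting a prime factor by the Tur\'an--Kubilius inequality
goes back to Daboussi and K\'atai; see \cite{BSZ} for its use with horocycles. Combining an
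amplifier with the spectral gap is the principle of \cite{V}. The deepest input is Young's
theorem \cite{Y}. The step from a large sieve to high moments is in the spirit of Elliott
\cite{El}, and the threshold $T^{1/2}$ arises as it does in Karatsuba's estimate for double
character sums \cite{Kar}. The combinatorial sieve of Sec.~\ref{sec:primes} is of the
standard kind described in \cite{DFI,Har,FM}. What is new there is the input: the bilinear
range in \cite{SU} is $N^{3/19}$, or $N^{1/5}$ conditionally, whereas ours is $N^{1/4}$
for all $N$ and $N^{1/3}$ for all but very few $N$.

\subsection{Structure of paper.}
Sections \ref{sec:any} and \ref{sec:power} are independent of each other, and
Sec.~\ref{sec:primes} uses only the second. Three routine lemmas are postponed to
Sec.~\ref{sec:background}.

\section{Notation.}

From now on $\Gamma=\SL_2(\Z)$, $\quot=\Gamma\backslash G$, and $\mu$ is the invariant
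probability measure on $\quot$. All $L^2$ norms refer to probability measures. Put
\[
n(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\qquad
\Gamma_\infty=\{\pm n(j):j\in\Z\}.
\]
The closed horocycle of length $T$ is parametrized by
\[
x_T(t)=\Gamma a(1/T)n(t)=\Gamma n(t/T)a(1/T),\qquad t\in\R/T\Z .
\]
We fix a left-invariant Riemannian metric on $G$, and let $U$ be the closed unit ball about
the identity. We write $\|g\|$ for the largest absolute value of an entry of $g$. The height
$\height(g)=\max_{\gamma\in\Gamma}\im(\gamma g\cdot i)$ is the inverse square of the length
of a shortest nonzero vector of $\Z^2g$. Let $\mathcal F\subset G$ be a fundamental domain
for $\Gamma$ lying over the usual one in the upper half plane. The Sobolev norm
$S_{\infty,d}(f)$ is the sum of the supremum norms of the right derivatives of $f$ of order
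at most $d$, taken in a fixed basis of the Lie algebra.

The letters $p,\ell$ denote primes, $p\sim K$ means $K<p\le 2K$, and $e(x)=e^{2\pi ix}$.
Estimates involving $\eps$ hold for all $\eps>0$, with constants depending on $\eps$.

The bottom row identifies $\Gamma_\infty\backslash\Gamma$ with $\PP^1(\Q)$, and
$\Gamma_0(Q)\backslash\Gamma$ with $\PP^1(\Z/Q\Z)$. Points $(c:d)$ of $\PP^1(\Q)$ are always
written with $c,d$ coprime integers. If $h$ is a function on $\Gamma_0(Q)\backslash G$ and
$p\nmid Q$, then $g\mapsto h(a(p)g)$ is left invariant by $\Gamma_0(pQ)$. We set
\[
\Hk_ph(g)=\frac1{p+1}\sum_{\beta\in\Gamma_0(pQ)\backslash\Gamma_0(Q)}h(a(p)\beta g),
\qquad D_ph(g)=h(a(p)g)-\Hk_ph(g).
\]
Both operators commute with right translations. The following is immediate from the
definitions.
\begin{equation}\label{eq:key}
\parbox{0.84\textwidth}{For $f$ on $\quot$ and $u\in G$, the function
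$\gamma\mapsto D_pf(\gamma u)$ on $\Gamma$ factors through $\PP^1(\F_p)$, and has mean zero
there.}
\end{equation}

\section{Sets of arbitrary polynomial sparsity.}\label{sec:any}

In this section $\E$ denotes the logarithmic average over a finite set of positive integers:
$\E_r\Phi(r)=\sum_r r^{-1}\Phi(r)\big/\sum_r r^{-1}$.

\begin{thm}\label{thm:any}
Fix $0<\kappa<\delta$. Let $T\to\infty$ along a sequence, and put $R=T^\kappa$. For each $T$
let $\nu$ be a probability measure on $\{g\in G:\|g\|\le T\}$ such that
\begin{equation}\label{eq:nonconc}
\nu(\Gamma_\infty gU)\le T^{-\delta}\qquad\text{for all }g\in G.
\end{equation}
Then, for every $f\in C_c(\quot)$ with $\mu(f)=0$,
\begin{equation}\label{eq:any}
\E_{r\le R}\left|\int f(a(r)g)\,d\nu(g)-\mu(f)\right|\longrightarrow0 .
\end{equation}
If moreover $\nu\{g:\height(g)>T^\eta\}\to0$ for each $\eta>0$, then \eqref{eq:any} holds for
every $f\in C_c(\quot)$.
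\end{thm}

The first assertion is equidistribution up to escape of mass. Escape cannot be excluded in
general, since $\nu$ may live at height above $R^2$.

\begin{cor}\label{cor:shah}
Let $g_0\in G$ be such that the horocycle through $\Gamma g_0$ is not periodic. Let
$(t_j)$ be a positive sequence of at most polynomial growth with $t_{j+1}-t_j\ge1$, and let
$0<\kappa<1$. Then, for $f\in C_c(\quot)$ with $\mu(f)=0$,
\[
\lim_{J\to\infty}\ \E_{r\le J^\kappa}\Big|\frac1J\sum_{j\le J}f\big(a(r)g_0\,n(t_j)\big)\Big|=0 .
\]
\end{cor}

\begin{proof}
As $t\to\infty$, the point $g_0n(t)\cdot i$ tends to the real number $g_0\cdot\infty$.
Suppose that $g_0n(t')\in\pm n(l)g_0n(t)U^{-1}U$ with $l\in\Z$ and $t,t'$ large. Comparing
real parts gives $l=0$, and hence $|t-t'|\ll1$. So each set $\Gamma_\infty gU$ contains
$O_{g_0}(1)$ of the points $g_0n(t_j)$. Apply Thm.~\ref{thm:any} to the uniform measure on the
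first $J$ of them, with $T$ a sufficiently large fixed power of $J$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:any}]
By approximation we may take $f$ smooth. For the second assertion we replace $f$ by
$f-\mu(f)$, so that $\mu(f)=0$ in both cases. Implicit constants may depend on
$f,\delta,\kappa$. Put $I(r)=\int f(a(r)g)\,d\nu(g)$.

Let $s$ be large, with $\kappa/s<\delta-\kappa$. It is held fixed while $T\to\infty$. Choose
a finite set $\mathcal L$ of primes, depending only on $s$, with
$\sum_{\ell\in\mathcal L}1/\ell\ge e^s$, and let $Q$ be their product. Let $\mathcal P$ be the
set of primes in $(R^{e^{-s}/s},R^{1/s}]$. Then $\sum_{p\in\mathcal P}1/p=s+o(1)$, and
$\mathcal P$ is disjoint from $\mathcal L$ for large $T$. Below, $\ell$, $p$ and $r$ range
over $\mathcal L$, $\mathcal P$ and $[1,R]$.

\emph{Step 1: extracting two prime factors.} Let $\Phi$ be a function on the positive
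integers with $|\Phi|\le1$. Let $\mathcal Q$ be a set of primes not exceeding $R^{1/s}$, let
$\sigma$ be the sum of their reciprocals, and let $\omega(r)$ count those dividing $r$. For
$q\in\mathcal Q$ we have
\[
\E_r1_{q|r}\Phi(r)=q^{-1}\big(\E_r\Phi(qr)+O(1/s)\big),
\]
and $\E_r1_{d|r}\le1/d$ for all $d$. Hence $\E_r\omega=\sigma(1+O(1/s))$ and
$\E_r\omega^2\le\sigma^2+\sigma$, so that $\E_r|\omega/\sigma-1|\ll\sigma^{-1/2}+s^{-1/2}$.
Inserting the weight $\omega/\sigma$ gives
\[
\E_r\Phi(r)=\E_r\E_{q\in\mathcal Q}\Phi(qr)+O(\sigma^{-1/2}+s^{-1/2}).
\]
We apply this with $\mathcal L$ and then with $\mathcal P$, and obtain
\begin{equation}\label{eq:TK}
\E_r|I(r)|=\E_r\E_p\E_\ell|I(\ell pr)|+O(s^{-1/2}).
\end{equation}

\emph{Step 2: the amplifier.} Fix $r$, and let $\nu_r$ be the image of $\nu$ under
$g\mapsto a(r)g$. For each $p$ there are complex numbers $\epsilon_\ell$ of modulus $1$ with
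\begin{equation}\label{eq:amp}
\E_\ell|I(\ell pr)|=\int h(a(p)g)\,d\nu_r(g),\qquad h(g)=\E_\ell\,\epsilon_\ell f(a(\ell)g).
\end{equation}
The function $h$ lives on $\Gamma_0(Q)\backslash G$. It depends on $p$ and $r$, but
$S_{\infty,2}(h)\le S_{\infty,2}(f)$. Write $f(a(\ell)\,\cdot)=D_\ell f+\Hk_\ell f$. By
\eqref{eq:key} and the Chinese remainder theorem, the $D_\ell f$ are pairwise orthogonal on
$\Gamma_0(Q)\backslash G$. By Lem.~\ref{lem:hecke}, $\|\Hk_\ell f\|_2\ll\ell^{-1/4}$. Since
$\sum\ell^{-2}$ and $\sum\ell^{-5/4}$ converge,
\begin{equation}\label{eq:hnorm}
\|h\|_2\ll e^{-s}.
\end{equation}

\emph{Step 3: the larger sieve.} The preimage of $\Gamma_\infty gU$ under $a(r)$ is the union
of the sets $\Gamma_\infty n(j/r)a(r)^{-1}gU$, $0\le j<r$. So \eqref{eq:nonconc} gives
$\nu_r(\Gamma_\infty gU)\le T^{\kappa-\delta}$.

Write each $g$ in the support of $\nu_r$ as $\gamma u$, with $\gamma\in\Gamma$ and
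$u\in\mathcal F$, and let $v\in\PP^1(\Q)$ be the bottom row of $\gamma$. Both $\height(u)$ and
$\|\gamma\|$ are at most $T^{O(1)}$. The relevant part of $\mathcal F$ can therefore be cut into
$O_s(\log T)$ pieces of diameter at most $1/s$. A \emph{cell} $C$ is the set of $g$ for which
$u$ lies in a given piece and $v$ in a given class of $\PP^1(\Z/Q\Z)$. We discard cells of
measure zero, and choose a point $u_C$ in the piece belonging to $C$.

Let $m(C)=\nu_r(C)$, and let $m(C,v)$ be the mass of the part of $C$ with bottom row $v$. That
part lies in a single set $\Gamma_\infty\gamma u_CU$, so $m(C,v)\le T^{\kappa-\delta}$. For
$\theta\in\PP^1(\F_p)$ let $m_p(C,\theta)$ be the sum of $m(C,v)$ over $v\equiv\theta$, and put
\[
Z_p=(p+1)\sum_C\frac1{m(C)}\sum_\theta m_p(C,\theta)^2 .
\]
Two distinct points $(c:d)$, $(c':d')$ agree modulo $p$ exactly when $p$ divides $cd'-c'd$,
a nonzero integer of size $T^{O(1)}$. The sum of $\log p$ over such primes is $O(\log T)$.
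Expanding the square and separating the diagonal, we find
\[
\sum_{p\in\mathcal P}\frac{\log p}{p+1}Z_p\ll\sum_C\Big(m(C)\log T+T^{\kappa-\delta}R^{1/s}\Big)
\ll\log T
\]
for large $T$. Since $\log p\ge\kappa e^{-s}s^{-1}\log T$ on $\mathcal P$, it follows that
\begin{equation}\label{eq:Z}
\E_pZ_p\ll e^s .
\end{equation}

\emph{Step 4: conclusion.} Given $p$, call a cell \emph{low} if $\height(u_C)\le p^{1/4}$,
\emph{high} if $\height(u_C)\ge p^2$, and \emph{intermediate} otherwise. We estimate the
contribution of each kind to \eqref{eq:amp}.

Replacing $u$ by $u_C$ costs $O(1/s)$. The value $h(a(p)\gamma u_C)$ depends only on $C$ and on
the class $\theta$ of $v$ modulo $p$. The mean of its squared modulus over $\theta$ is a value
of $\Hk_p|h|^2$ at a point of height $\height(u_C)$. For a low cell this is
$\|h\|_2^2+O_s(p^{-1/8})$, by Lem.~\ref{lem:hecke}. By Cauchy--Schwarz in $(C,\theta)$, the low
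cells contribute at most
\[
Z_p^{1/2}\big(\|h\|_2+o(1)\big)+O(1/s).
\]
By \eqref{eq:hnorm} and \eqref{eq:Z}, the average of this over $p$ is $O(e^{-s/2}+1/s)+o(1)$.

A cell of height $H$ is intermediate only when $H^{1/2}<p<H^4$. These primes have bounded sum
of reciprocals. So the intermediate cells contribute $O(1/s)$ on average over $p$.

The lattice $\Z^2a(\ell p)g$ contains $(\ell p)^{1/2}\Z^2g$, whence
$\height(a(\ell p)g)\ge\height(g)/\ell p$. If $f$ has compact support, the high cells
therefore contribute nothing once $T$ is large.

For the second assertion we show instead that the high cells have mass $o(1)$ on average over
$r$. They lie above the height $H_0=R^{e^{-s}/s}$. The set of $g$ with $\|g\|\le T$ and
$\im(g\cdot i)>1/R$ is covered by $O(R+\log T)$ sets $\Gamma_\infty g'U$, so it has
$\nu$-measure $o(1)$. By hypothesis, so does the set of $g$ with $\height(g)>H_0^{1/2}$. For
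every other $g$, Lem.~\ref{lem:height} and partial summation show that
$\{r:\height(a(r)g)>H_0\}$ has logarithmic density $O(T^\eps H_0^{-1/4})=o(1)$ in $[1,R]$.

In both cases \eqref{eq:TK} now gives $\limsup_T\E_r|I(r)|\ll s^{-1/2}$. Let $s\to\infty$.
\end{proof}

\section{Power savings on closed horocycles.}\label{sec:power}

\subsection{Statements.}
Multiplying time by $p$ on a closed horocycle amounts to applying $a(p)$ on the left and
$a(1/p)$ on the right. Accordingly, for $f\in C^\infty(\quot)$ and $t\in\R/T\Z$, we put
\[
\Delta_p(t)=f\big(x_T(pt)\big)-\Hk_pf\big(x_T(t)a(1/p)\big).
\]
The subtracted term is close to $\mu(f)$ except high in the cusp, by Lem.~\ref{lem:hecke}.

\begin{thm}\label{thm:moment}
Let $T,K\ge2$, let $k\ge1$ be an integer, and let $A\subset\R/T\Z$ be $1$-separated. For any
complex numbers $b_p$,
\[
\sum_{t\in A}\Big|\sum_{p\sim K}b_p\Delta_p(t)\Big|^{2k}\ll_{k}
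(KT)^\eps\,(KT+K^{2k})\Big(\sum_{p\sim K}|b_p|^2\Big)^kS_{\infty,2}(f)^{2k}.
\]
\end{thm}

\begin{thm}\label{thm:half}
Given $0<\kappa<\delta\le1/2$ there is $\eta>0$ with the following property. Let
$f\in C^\infty(\quot)$ have all $S_{\infty,d}(f)$ finite. Let $A\subset\R/T\Z$ be any
$1$-separated set with $|A|\ge T^{1/2+\delta}$, and put $K=T^\kappa$. Then, for all but
$O(K^{1-\eta})$ primes $p\sim K$,
\[
\frac1{|A|}\sum_{t\in A}f\big(x_T(pt)\big)=\mu(f)+O(K^{-\eta}+\rho),
\]
where $\rho$ is the proportion of $t\in A$ with $\height(x_T(t)a(1/K))>K^{1/4}$. If $f$ is
cuspidal, the term $\rho$ may be omitted. The constants depend only on $f,\delta,\kappa$.
\end{thm}

\begin{rem}
One may take $A=\{j^c:j^c\le T\}$ with $1\le c<2$. If $T=q$ is prime, one may take any coset of
a subgroup of $\F_q^\times$ of order at least $q^{1/2+\delta}$. For a general subset of
$\F_q^\times$, the classical approach expands $f(x_q(t))$ in Dirichlet characters; for a cusp
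form the coefficients are the twisted periods of \cite[Sec.~6]{V}. Even a Lindel\"of bound for
these gives only
$\sum_{p\sim K}\big||A|^{-1}\sum_{t\in A}f(x_q(pt))\big|^2\ll q^{1+\eps}/|A|$,
which is trivial unless $|A|>q/K$.
\end{rem}

\subsection{Moments on the projective line.}
We use Young's large sieve for rational numbers \cite[Thm.~1.3]{Y} in its dual form. For
$X,Q\ge1$ and complex numbers $\beta_\chi$ indexed by the primitive Dirichlet characters of
modulus at most $Q$,
\begin{equation}\label{eq:young}
\sum_{\substack{(c:d)\in\PP^1(\Q)\\0<|cd|\le X}}\Big|\sum_\chi\beta_\chi\chi(c)\overline{\chi(d)}\Big|^2
\ll(X+Q^2)^{1+\eps}\sum_\chi|\beta_\chi|^2 .
\end{equation}

\begin{lem}\label{lem:P1}
Let $X,K\ge2$. For each $p\sim K$ let $\phi_p:\PP^1(\F_p)\to\C$ have mean zero, and put
$B^2=\sum_p\|\phi_p\|_\infty^2$. Then
\[
\sum_{\substack{(c:d)\in\PP^1(\Q)\\|cd|\le X}}\Big|\sum_{p\sim K}\phi_p(c:d)\Big|^{2k}
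\ll_k(XK)^\eps(X+K^{2k})B^{2k}.
\]
\end{lem}

\begin{proof}
By Cauchy--Schwarz, the two points with $cd=0$ contribute $O_k(K^kB^{2k})$. Assume now that
$cd\ne0$. Expand the restriction of $\phi_p$ to $\F_p^\times\subset\PP^1(\F_p)$ in characters,
and let
\[
w_p=w_p(c:d)=\sum_{\chi\ne\chi_0\ (\mathrm{mod}\ p)}\beta_\chi\chi(c)\overline{\chi(d)},
\qquad\sum_{\chi\ne\chi_0}|\beta_\chi|^2\le\|\phi_p\|_\infty^2,
\]
be the nonprincipal part. Then $|w_p|\le2\|\phi_p\|_\infty$. If $p\mid cd$, then $w_p=0$.
Otherwise $\phi_p-w_p$ is the mean of $\phi_p$ over $\F_p^\times$, which is at most
$2\|\phi_p\|_\infty/(p-1)$ in modulus because $\phi_p$ has mean zero on $\PP^1(\F_p)$. As $cd$
has $O(\log X)$ prime factors, $\sum_p|\phi_p-w_p|\ll B(\log X)^{1/2}$. There are $O(X\log X)$
points $(c:d)$, so it is enough to treat $S=\sum_pw_p$.

Let $e_k$ be the $k$th elementary symmetric function of the $w_p$. For $j\ge2$ we have
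$|\sum_pw_p^j|\le(2B)^j$. Newton's identities therefore give
\[
k!\,e_k=S^k+O_k\Big(\sum_{j=2}^kB^j|S|^{k-j}\Big).
\]
If $|S|/B$ exceeds a constant depending on $k$, the error is at most $|S|^k/2$. So in all cases
$|S|^{2k}\ll_k|e_k|^2+B^{2k}$.

A product of nonprincipal characters to $k$ distinct prime moduli is primitive, and determines
its factors. Hence $e_k$ is a combination of the functions $\chi(c)\overline{\chi(d)}$, with
$\chi$ primitive of modulus at most $(2K)^k$, and the squared moduli of its coefficients sum to
at most $B^{2k}$. Now apply \eqref{eq:young}.
\end{proof}

\subsection{Transfer to the horocycle.}

\begin{prop}\label{prop:moment}
Let $X,K\ge2$, and let $f_p\in C^\infty(\quot)$ for $p\sim K$. Let $g_j=n(\xi_j)a(y_j)$, where
the $\xi_j$ are $1/X$-separated modulo $1$ and $1/2\le Xy_j\le1$. Then
\[
\sum_j\Big|\sum_{p\sim K}D_pf_p(g_j)\Big|^{2k}\ll_k(XK)^\eps(X+K^{2k})
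\Big(\sum_{p\sim K}S_{\infty,2}(f_p)^2\Big)^k .
\]
\end{prop}

\begin{proof}
Put $\Phi=\sum_pD_pf_p$, a function on $\Gamma_\infty\backslash G$. Fix a bounded open set
$\Omega\subset G$ containing $a(y)$ for $1/2\le y\le1$. The Sobolev inequality in dimension
three gives
\[
|\Phi(g_j)|^{2k}\ll_k\sum_{\mathcal D}\int_\Omega
\big|\mathcal D\Phi\big(n(\xi_j)a(1/X)\omega\big)\big|^{2k}d\omega,
\]
where $\mathcal D$ runs over the right derivatives of order at most $2$. If
$g\in n(\xi_j)a(1/X)\Omega$, then $g\cdot i=\xi_j+O(1/X)$ and $\im(g\cdot i)\ge1/(C_0X)$ for an
absolute constant $C_0$. So these sets cover each point of $\Gamma_\infty\backslash G$ a bounded
number of times, and they lie in $\mathcal R=\{g:\im(g\cdot i)\ge1/(C_0X)\}$. Since
$\mathcal D\Phi=\sum_pD_p(\mathcal Df_p)$, it suffices to show that
\begin{equation}\label{eq:strip}
\int_{\Gamma_\infty\backslash\mathcal R}|\Phi|^{2k}\,dg\ll_k(XK)^\eps(X+K^{2k})
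\Big(\sum_p\|f_p\|_\infty^2\Big)^k .
\end{equation}

The left side equals $\int_{\mathcal F}\sum_\gamma|\Phi(\gamma u)|^{2k}du$, where $\gamma$ runs
over those elements of $\Gamma_\infty\backslash\Gamma$ with $\gamma u\in\mathcal R$. Put
$z=u\cdot i$, so that $|z|\ge1$ and $|\mathrm{Re}\,z|\le1/2$. If $\gamma$ has bottom row $(c,d)$,
then
\[
|cz+d|^2\ge c^2|z|^2-|cd|+d^2\ge(2|z|-1)|cd|\ge|cd|\,\im z .
\]
Thus $|cd|\le1/\im(\gamma z)\le C_0X$, uniformly in $u$. By \eqref{eq:key}, Lem.~\ref{lem:P1}
applies to the sum over $\gamma$. As $\mathcal F$ has finite volume, \eqref{eq:strip} follows.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:moment}]
Take $f_p(x)=b_pf(xa(K/p))$. Then $S_{\infty,2}(f_p)\ll|b_p|S_{\infty,2}(f)$, and
\begin{equation}\label{eq:transfer}
b_p\Delta_p(t)=D_pf_p\big(n(t/T)a(1/(KT))\big).
\end{equation}
Apply Prop.~\ref{prop:moment} with $X=KT$.
\end{proof}

\begin{rem}
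The proof only needs $A$ to be $1/K$-separated. Averaging over such sets, we see that the mean
of $|\sum_pb_p\Delta_p|^{2k}$ over the whole horocycle is $O(T^\eps\|b\|_2^{2k})$ when
$K^{2k-1}\le T$. This is the order of magnitude for independent random variables.
\end{rem}

\begin{proof}[Proof of Thm.~\ref{thm:half}]
Let $E_p=|A|^{-1}\sum_{t\in A}\Delta_p(t)$, and take $b_p=\overline{E_p}$. H\"older's inequality
and Thm.~\ref{thm:moment} give, for every $k$,
\[
\sum_{p\sim K}|E_p|^2\ll_kT^\eps\Big(\frac{KT+K^{2k}}{|A|}\Big)^{1/k}.
\]
The interval $(\frac12-\delta+\kappa,\frac12+\delta)$ is longer than $\kappa$, so it contains
$k\kappa$ for some $k\ge1$. For this $k$, both $KT/|A|$ and $K^{2k}/|A|$ are smaller than $K^k$
by a power of $T$. Hence $\sum_p|E_p|^2\ll K^{1-3\eta}$ for some $0<\eta\le1/8$, and
$|E_p|\le K^{-\eta}$ with $O(K^{1-\eta})$ exceptions. Finally, by Lem.~\ref{lem:hecke}, the mean
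over $A$ of $\Hk_pf(x_T(t)a(1/p))$ is $\mu(f)+O(K^{-1/8}+\rho)$, and it is $O(K^{-1/4})$ if $f$
is cuspidal.
\end{proof}

\section{Application to prime Hecke orbits.}\label{sec:primes}

For an integer $N\ge2$, let $\pi_N$ be the probability measure on $\quot$ given by
\[
\pi_N(f)=\frac1{\pi(N)}\sum_{p\le N}f\big(x_N(p)\big).
\]
The point $x_N(p)$ lies over $(p+i)/N$.

\begin{thm}\label{thm:primes}
\begin{enumerate}
\item[(i)] There is a set $\mathcal E$ of positive integers, with
$|\mathcal E\cap[1,Y]|\ll Y^\eps$ for every $\eps>0$, such that $\pi_N\to\mu$ weakly as
$N\to\infty$ outside $\mathcal E$.
\item[(ii)] Every weak limit $\nu$ of the full sequence $(\pi_N)$ satisfies
$C^-\mu\le\nu\le C^+\mu$, where
\[
C^-=1-2\int_1^2\frac{\log u}{1+u}\,du=0.705\ldots,\qquad C^+=1+2\log\frac43=1.575\ldots.
\]
\end{enumerate}
\end{thm}

We test against the space $\mathcal T$ of Sec.~\ref{subsec:test}, which is spanned by the
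constants, cusp forms and incomplete Eisenstein series. In Sections
\ref{subsec:typeI}--\ref{subsec:rough} we fix $f\in\mathcal T$ with $\mu(f)=0$, and a smooth
function $0\le W\le1$ with compact support in $(0,1)$. Implicit constants may depend on both.
For integers $l$ we put
\[
F_N(l)=W(l/N)f\big(x_N(l)\big).
\]

\subsection{Linear sums.}\label{subsec:typeI}
The level of distribution $1/2$ for linear sums is already in \cite{SU}. We give a short proof
in the form we need.

\begin{prop}\label{prop:typeI}
For $1\le D\le N^{1/2}$ we have
$\sum_{d\le D}\big|\sum_mF_N(dm)\big|\ll N^{3/4+\eps}D^{1/2}$.
\end{prop}

\begin{proof}
Write $f(x_N(t))=\sum_hc_N(h)e(ht/N)$, and put
$V(\xi)=\sum_h|c_N(h)||\widehat W(\xi-h)|$. By Poisson summation,
$|\sum_mF_N(dm)|\le(N/d)\sum_{j\in\Z}V(jN/d)$. After reducing $j/d$ to lowest terms, the sum
over $d\le D$ is
\[
\ll N\log N\sum_{r\le D}\frac1r\sum_{(j,r)=1}V(jN/r).
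\]
Consider the range $R/2<r\le R$, where $R\le2D$. By Lem.~\ref{lem:test}, the terms with
$|j/r|>N^\eps$ are negligible. The remaining $O(R^2N^\eps)$ points $jN/r$ are $1/4$-separated.
By H\"older's inequality and Lem.~\ref{lem:test}, the sum of $V^4$ over them is
$\ll\sum_h|c_N(h)|^4\ll N^{-1+\eps}$. So the sum of $V$ is $\ll R^{3/2}N^{-1/4+\eps}$. Now sum
over dyadic $R$.
\end{proof}

\subsection{Bilinear sums.}
For coefficients $|b_p|\le1$, put
\[
\mathcal B(N,K;b)=\sum_m\Big|\sum_{p\sim K}b_pF_N(pm)\Big|.
\]

\begin{prop}\label{prop:typeII}
\begin{enumerate}
\item[(a)] For $2\le K\le N^{1/2}$,
\[
\mathcal B(N,K;b)\ll N^{1+\eps}\big(K^{-1/8}+(K^4/N)^{1/6}\big).
\]
\item[(b)] Let $\mathcal N$ be any set of $J\le Y^{1/10}$ integers in $(Y,2Y]$, and let
$Y^{1/5}\le K\le2Y^{1/3}$. If $b$ is independent of $N$, then
\[
\sum_{N\in\mathcal N}\mathcal B(N,K;b)\ll J^{19/20}Y^{1+\eps}.
\]
\end{enumerate}
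\end{prop}

\begin{proof}
We may assume that $K$ and $Y$ are large. Only those $m$ with $N/K\ll m\le N/K$ occur. With $m$
so restricted, Mellin inversion removes the weight $W(pm/N)$. It replaces $b_p$ by
$b_pp^{-i\tau}$, and introduces an integral over $\tau$ against a fixed finite measure. Next we
write
\[
f\big(x_N(pm)\big)=\Delta_p(m)+\Hk_pf\big(x_N(m)a(1/p)\big),
\]
with $\Delta_p$ formed for $T=N$.

We first dispose of the second term. Let $g_0=n(1/N)a(N^{-2})$. This has bounded height, since
$-1/(g_0\cdot i)$ has imaginary part $N^2/(N^2+1)$. We have
$x_N(m)a(1/p)=\Gamma a(m)g_0\,a(N/(pm))$, and the last factor is bounded. By
Lem.~\ref{lem:height}, all but $O(N^{1+\eps}K^{-9/8})$ of our $m$ satisfy
$\height(a(m)g_0)\le K^{1/4}$. For these $m$ the second term is $O(K^{-1/8})$, by
Lem.~\ref{lem:hecke}. Its total contribution is thus $O(N^{1+\eps}K^{-1/8})$ for each $N$. This
is acceptable in (a), and also in (b), where $K^{-1/8}\le J^{-1/4}$.

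(a) By H\"older's inequality and Thm.~\ref{thm:moment} with $k=3$, the terms $\Delta_p$
contribute
\[
\ll N^\eps(N/K)^{5/6}(KN+K^6)^{1/6}K^{1/2}=N^{1+\eps}\big(K^{-1}+K^4/N\big)^{1/6}.
\]

(b) By \eqref{eq:transfer}, $\sum_pb_p\Delta_p(m)=\Phi\big(n(m/N)a(1/(KN))\big)$, where
$\Phi=\sum_pD_pf_p$ does not depend on $N$. Put $X=KY$ and $M=2Y/K$. Cover $(0,1/K]$ by
consecutive intervals $I$ of length $1/X$. Let $w(I)$ be the number of pairs $(m,N)$ with
$m/N\in I$, and let $\Phi_I$ be the largest of the corresponding values of $|\Phi|$ (or $0$ if
there are none). Apply Prop.~\ref{prop:moment} with $k=2$ to the even and the odd intervals
separately. Since $K^4\ll X$, we get $\sum_I\Phi_I^4\ll Y^{1+\eps}K^3$. Also
$\sum_Iw(I)\le JM$. We claim that
\begin{equation}\label{eq:spacing}
\sum_Iw(I)^2\ll J^{9/5}M .
\end{equation}
Granting this, the result follows from
\[
\sum_Iw(I)\Phi_I\le\Big(\sum_Iw(I)\Big)^{1/2}\Big(\sum_Iw(I)^2\Big)^{1/4}
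\Big(\sum_I\Phi_I^4\Big)^{1/4}\ll J^{19/20}Y^{1+\eps}.
\]

The left side of \eqref{eq:spacing} is at most $\sum_{N,N'\in\mathcal N}\varrho(N,N')$, where
$\varrho(N,N')$ counts the $m\le M$ for which $mN'/N$ is within $2/K$ of an integer. Put
$L=J^{1/5}$, and suppose that $\varrho(N,N')>2M/L$. Then two of these $m$ differ by some
$1\le q\le L$, and the distance $\theta$ from $qN'/N$ to $\Z$ is at most $4/K$.

Suppose that $\theta>0$. As $m$ runs through a class modulo $q$, the number $mN'/N$ moves modulo
$1$ in steps of length $\theta$, through a total distance at most $M\theta/q$. It visits the
$2/K$-neighbourhood of $\Z$ at most $M\theta/q+2$ times, and each visit accounts for at most
$8/(K\theta)$ values of $m$. Hence
\[
2M/L<\varrho(N,N')\le8M/K+16L/(K\theta).
\]
Since $8/K\le1/L$, we get $\theta\le8L^2/Y$. This also holds if $\theta=0$.

Therefore $qN'=jN+j'$ for some integers $j\ll L$ and $j'\ll L^2$. Given $N$, this leaves
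$O(L^4)$ possibilities for $N'$. So $\sum\varrho(N,N')\ll J(L^4M+JM/L)$, which is
\eqref{eq:spacing}.
\end{proof}

\subsection{Sums over integers free of small prime factors.}\label{subsec:rough}
Fix $0<\delta\le1/40$. Let $z$ be the largest power of $2$ not exceeding $N^{1/4-\delta}$, and
put $D=N^{1/2-\delta}$. Write $P^-(l)$ for the least prime factor of $l$.

\begin{lem}\label{lem:rough}
Let $\vartheta(l)=1+\sum_{p|l,\ z<p\le D}\alpha_p$, where $|\alpha_p|\le1$. Then, as $N\to\infty$,
\[
\sum_{P^-(l)>z}\vartheta(l)F_N(l)=o(N/\log N).
\]
\end{lem}

\begin{proof}
Note that $\vartheta(l)\ll1$ for $l\le N$. Fix a large $s$ and put $z_0=N^{\delta/(2s)}$. Our sum
is $\Sigma_1-\Sigma_2$, where $\Sigma_1$ is taken over $P^-(l)>z_0$ and $\Sigma_2$ over
$z_0<P^-(l)\le z$.

For $\Sigma_2$ we use Ramar\'e's identity. Let $\omega(m)$ count the primes in $(z_0,z]$ that
divide $m$. Only $O(N/z_0)$ of the $l$ in question fail to be squarefree, and
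$\vartheta(pm)=\vartheta(m)$ for $p\le z$. Hence
\[
\Sigma_2=\sum_{P^-(m)>z_0}\frac{\vartheta(m)}{1+\omega(m)}\sum_{z_0<p\le z}F_N(pm)+O(N/z_0).
\]
By Prop.~\ref{prop:typeII}(a), this is $\ll N^{1+\eps}(z_0^{-1/8}+N^{-2\delta/3})$.

For $\Sigma_1$ we use the fundamental lemma of the sieve \cite[Lem.~6.3]{IK}. It provides
weights $|\lambda_d^\pm|\le1$, supported on squarefree $d\le N^{\delta/2}$ with all prime
factors at most $z_0$, such that
\[
\sum_{d|l}\lambda^-_d\le1_{P^-(l)>z_0}\le\sum_{d|l}\lambda^+_d,\qquad
\sum_d\frac{\lambda_d^\pm}d=\big(1+O(e^{-s})\big)\prod_{p\le z_0}\Big(1-\frac1p\Big).
\]
Replacing $1_{P^-(l)>z_0}$ by its majorant changes $\Sigma_1$ by
$O(e^{-s}N/\log z_0+N^{\delta/2})$. What remains is a combination, with bounded coefficients,
of linear sums to distinct moduli up to $N^{1/2-\delta/2}$. By Prop.~\ref{prop:typeI} it is
$\ll N^{1-\delta/4+\eps}$. Altogether our sum is
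$(O(se^{-s}/\delta)+o(1))N/\log N$, and $s$ is arbitrary.
\end{proof}

\subsection{Proof of Thm.~\ref{thm:primes}.}
Keep $\delta,z,D$ as above, and put $u_p=\log p/\log N$. We apply Lem.~\ref{lem:rough} to
\[
\vartheta^-(l)=1-\sum_{p|l,\ z<p\le D}1,\qquad\vartheta^+(l)=1+\sum_{p|l,\ z<p\le D}(1-4u_p).
\]
Consider the $l$ with $P^-(l)>z$ and $W(l/N)\ne0$, so that $N\ll l<N$. Call such an $l$
\emph{regular} if it is squarefree and has no prime factor in $(z,N^{1/4}]\cup(D,N^{1/2}]$. By
the upper bound sieve and Mertens' theorem, there are $O(\delta N/\log N)$ irregular $l$ when
$N$ is large. For large $N$ a regular $l$ is of one of three types:
\[
\begin{array}{l|c|c}
&\vartheta^-(l)&\vartheta^+(l)\\\hline
l\text{ prime}&1&1\\
l=pp',\quad N^{1/4}<p\le D<p'&0&2-4u_p\\
l=p_1p_2p_3,\quad N^{1/4}<p_i\le D&-2&4-4\log l/\log N
\end{array}
\]
In particular $\vartheta^-\le1_{\mathrm{prime}}\le\vartheta^+$ on regular $l$. The last entry of
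the table is $O(1/\log N)$. The prime number theorem now gives
\[
\sum_{P^-(l)>z}\vartheta^\pm(l)W(l/N)=\Big(C^\pm\int W+O(\delta)+o(1)\Big)\frac N{\log N},
\]
with
\[
C^+=1+\int_{1/4}^{1/2}\frac{2-4u}{u(1-u)}\,du,\qquad
C^-=1-\frac2{3!}\iint_{u,\,v,\,1-u-v\,\ge\,1/4}\frac{du\,dv}{uv(1-u-v)} .
\]
These are the constants in the statement. (One sixth of the double integral is the part of
Buchstab's function that counts three prime factors, namely
$\int_3^4\log(u-2)(u-1)^{-1}du$.)

\begin{proof}[Proof of (ii)]
Let $f\in\mathcal T$ be nonnegative. Apply Lem.~\ref{lem:rough} to $f-\mu(f)$, and then let
$\delta\to0$. We find that every limit point of
\[
\frac{\log N}N\sum_pW(p/N)f\big(x_N(p)\big)
\]
lies between $C^-\mu(f)\int W$ and $C^+\mu(f)\int W$. By the prime number theorem we may let
$W$ increase to the indicator function of $(0,1)$. By Lem.~\ref{lem:test}, every nonnegative
function in $C_c(\quot)$ is a uniform limit of nonnegative elements of $\mathcal T$.
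\end{proof}

\begin{proof}[Proof of (i)]
Fix $f\in\mathcal T$ with $\mu(f)=0$, and fix $W$. Let $\mathcal B^*(N)$ be the sum of
$\mathcal B(N,K;1)$ over the powers of two $K\in[N^{1/5},N^{1/3}]$, and put
\[
\mathcal E(f,W)=\{N:\mathcal B^*(N)>N/\log^2N\}.
\]
If this set contains $J\le Y^{1/10}$ elements of $(Y,2Y]$, then Prop.~\ref{prop:typeII}(b)
gives $J\ll J^{19/20}Y^\eps$. So it has $O(Y^\eps)$ elements up to $Y$.

Let $\mathcal S$ be the set of products of three distinct primes exceeding $z$. The table and
Lem.~\ref{lem:rough} give
\[
\sum_pF_N(p)=2\sum_{l\in\mathcal S}F_N(l)+\big(O(\delta)+o(1)\big)\frac N{\log N}.
\]
Let $z'$ be the power of $2$ in $(N^{1/3},2N^{1/3}]$, and let $\omega'(m)$ count the primes in
$(z,z']$ that divide $m$. Every element of $\mathcal S$ below $N$ has a prime factor in
$(z,z']$. Hence
\[
\sum_{l\in\mathcal S}F_N(l)=\sum_{\substack{m=p_1p_2\\z<p_1<p_2}}\frac1{1+\omega'(m)}
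\sum_{z<p\le z'}F_N(pm)+O(N/z).
\]
For large $N$ we have $z\ge N^{1/5}$, so this is $O(\mathcal B^*(N)+N/z)$. As $\delta$ is
arbitrary, $\sum_pF_N(p)=o(N/\log N)$ for $N\notin\mathcal E(f,W)$.

It remains to combine the exceptional sets. Let $f$ run through a countable, uniformly dense
subset of $\{f\in\mathcal T:\mu(f)=0\}$, and let $W$ run through a sequence increasing to the
indicator function of $(0,1)$. List the resulting sets as $\mathcal E_1,\mathcal E_2,\dots$.
Choose an increasing sequence $Y_j\to\infty$ such that
$\mathcal E_1\cup\dots\cup\mathcal E_j$ has at most $Y^{1/j}$ elements up to $Y$ whenever
$Y\ge Y_j$. Then $\mathcal E=\bigcup_j(\mathcal E_j\cap[Y_j,\infty))$ has counting function
$Y^{o(1)}$, and contains all but finitely many elements of each $\mathcal E_j$. Outside
$\mathcal E$ we have $\pi_N(f)\to\mu(f)$ for all $f\in\mathcal T$, and so for all
$f\in C_c(\quot)$.
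\end{proof}

\begin{rem}
For a single $N$ and $N^{1/4}\le K\le N^{1/3}$, the fourth moment recovers the trivial bound for
$\mathcal B(N,K;b)$, up to $N^\eps$. This is why so few values of $N$ suffice in
Prop.~\ref{prop:typeII}(b). Any power saving in that range would remove the exceptional set.
\end{rem}

\section{Background on Hecke operators, heights and test functions.}\label{sec:background}

\subsection{Hecke operators.}

\begin{lem}\label{lem:hecke}
Let $p\nmid Q$, and let $h$ be a smooth function on $\Gamma_0(Q)\backslash G$ of integral zero,
with $S_{\infty,2}(h)<\infty$. Then
\[
\|\Hk_ph\|_2\ll p^{-1/4}\|h\|_2,\qquad|\Hk_ph(g)|\ll_Qp^{-1/4}\height(g)^{1/2}S_{\infty,2}(h).
\]
If $Q=1$ and $h$ is cuspidal, with all $S_{\infty,d}(h)$ finite, then
$\|\Hk_ph\|_\infty\ll_hp^{-1/4}$.
\end{lem}

\begin{proof}
The continuous spectrum is tempered, and the residual spectrum consists of the constants. So
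the bound of Kim and Sarnak \cite[App.~2]{Kim} shows that $\Hk_p$ has norm at most
$2p^{-1/2+7/64}$ on the functions of integral zero. The map $gU\to\Gamma_0(Q)\backslash G$ has
fibres of size $O(\height(g))$. The second estimate thus follows from the Sobolev inequality on
$gU$ and from the first, applied to the derivatives of $h$. For the third, use the fact that
the supremum of a cuspidal function is bounded by an $L^2$ Sobolev norm \cite[Sec.~9.2]{V}.
\end{proof}

\subsection{Heights of dilates.}

\begin{lem}\label{lem:height}
Let $R,H,T\ge1$, and let $g\in G$ satisfy $\|g\|\le T$ and $\im(g\cdot i)\le1/R$. Then
\[
\#\{r\le R:\height(a(r)g)>H\}\ll(RT)^\eps R\,\big(\height(g)/H\big)^{1/2}.
\]
\end{lem}

\begin{proof}
We have $(c,d)a(r)=r^{-1/2}(rc,d)$. So for each $r$ that is counted there is a nonzero
$(c,d)\in\Z^2$ with $|(rc,d)g|^2<R/H$. Here $c\ne0$, because
$|(0,1)g|^2=1/\im(g\cdot i)\ge R$. The unimodular lattice $\Z^2g$ has
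$O(R/H+(R\,\height(g)/H)^{1/2})$ nonzero vectors of squared length below $R/H$. Each determines
the nonzero integer $rc\ll R^{1/2}T$, and hence $O((RT)^\eps)$ values of $r$.
\end{proof}

\subsection{Test functions.}\label{subsec:test}
Let $\mathcal T$ be the span of the constants, the $\mathrm{SO}(2)$-finite vectors in the
irreducible cuspidal subrepresentations of $L^2(\quot)$ on which the Hecke operators act by
scalars, and the functions
\[
E_\psi(g)=\sum_{\gcd(c,d)=1}\psi\big((c,d)g\big),\qquad\psi\in C_c^\infty(\R^2\setminus\{0\}).
\]
The $E_\psi$ have compact support on $\quot$. All the norms $S_{\infty,d}$ are finite on
$\mathcal T$.

\begin{lem}\label{lem:test}
The uniform closure of $\mathcal T$ contains $C_c(\quot)$. If $f\in\mathcal T$ has $\mu(f)=0$,
and $f(x_N(t))=\sum_hc_N(h)e(ht/N)$, then for every $B>0$
\[
c_N(h)\ll_{f,B}N^{-1/2+\eps}\,\Lambda_f(h)\,(1+|h|/N)^{-B},
\]
where $\Lambda_f\ge0$ is independent of $N$ and $\sum_{|h|\le x}\Lambda_f(h)^4\ll_fx^{1+\eps}$ for
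$x\ge1$.
\end{lem}

\begin{proof}
Suppose a finite measure on $\quot$ annihilates the nonconstant generators of $\mathcal T$.
Convolve it with a function in $C_c^\infty(G)$ that is $\mathrm{SO}(2)$-finite on both sides.
The result has uniformly moderate growth and is orthogonal to every $E_\psi$. It is therefore
cuspidal and rapidly decreasing. It is also orthogonal to all cusp forms, so it vanishes. Hence
the measure is zero, and the first assertion follows from the Hahn--Banach theorem.

For a cusp form, $c_N(0)=0$ and $c_N(h)=\lambda(|h|)|h|^{-1/2}\mathcal W(h/N)$. Here $\lambda$
denotes the normalized Hecke eigenvalues and $\mathcal W$ is a Whittaker function. As $\Gamma$
has no exceptional spectrum, $\mathcal W(y)\ll|y|^{1/2-\eps}(1+|y|)^{-B}$. The bound
$\sum_{h\le x}|\lambda(h)|^4\ll x^{1+\eps}$ follows from $\lambda(h)^2=\sum_{d|h}\lambda(d^2)$
and the Rankin--Selberg bound for the symmetric square lift \cite{GJ}.

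For $E_\psi$, let $\widehat\psi$ be the Fourier transform in the second variable, and let
$r_c(h)$ be the Ramanujan sum modulo $|c|$. For large $N$, unfolding shows that the $h$th
coefficient of $E_\psi(x_N(t))$ is
\[
N^{-1/2}\sum_{c\ne0}\frac{r_c(h)}{|c|}\,\widehat\psi\Big(\frac c{\sqrt N},\frac h{c\sqrt N}\Big).
\]
Only $c\ll\sqrt N$ occur. If $h\ne0$, the inequality $|r_c(h)|\le\gcd(c,h)$ gives the stated
bound, with $\Lambda_f$ the divisor function. If $h=0$, we use
$\sum_{c\le x}\varphi(c)/c=x/\zeta(2)+O(\log(2+x))$ and partial summation. The expression is then
$\zeta(2)^{-1}\int\psi+O(N^{-1/2}\log N)$, and $\zeta(2)^{-1}\int\psi=\mu(E_\psi)$ by Siegel's
formula.
\end{proof}

\end{document}
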